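\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\makeatletter
\renewcommand{\@seccntformat}[1]{\csname the#1\endcsname.\enspace}
\makeatother
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\bf Log-concave density estimation with integrated $L_1$ loss in high dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\sc Abstract}
\end{center}
{\small
We study how many observations are needed to estimate a log-concave density on $\R^d$, or the uniform density on a convex body, under integrated $L_1$ loss. At fixed accuracy, the known lower bounds are exponential in $d$, while the known upper bounds are of the form $d^{O(d)}$. We show that $(C\log d)^{d/2}$ observations suffice, so that a sample size $d^{\Omega(d)}$ is not necessary. More generally, for all $n$ and $d$, the minimax risk equals $n^{-2/(d+4)}$ up to absolute constants and an explicit logarithmic factor, which is of order $\log d$ when $n\le d^{O(d)}$. The proof rests on a nonlinear scale modification. Smoothing the map that transports a normal distribution to a log-concave one costs no more in $L_1$ loss than a slight change of scale, and the smoothed maps lie close to a space of small dimension. As a consequence, the worst-case risk of the maximum likelihood estimator can exceed the minimax risk by a factor of order $d/\log d$.}

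\section{Introduction}

Let $X=(X_1,\ldots,X_n)$ be a sample from a Lebesgue density $q$ on $\R^d$. We assume only that $q$ belongs to the class $\F_d$ of upper semicontinuous log-concave densities. An estimator $\hat q(\cdot;X)$, which may be read as a predictive density for a further observation $Y\sim q$, is judged by the integrated $L_1$ loss and its risk
\begin{equation}
L(q,\hat q)=\|\hat q-q\|_1=\int_{\R^d}|\hat q(y)-q(y)|\,dy,\qquad
R(q,\hat q)=\E_q\,L\big(q,\hat q(\cdot;X)\big).
\end{equation}
Our interest is in the minimax risk and in the sample size needed for accuracy $\eps$:
\begin{equation}
R_{n,d}=\inf_{\hat q}\sup_{q\in\F_d}R(q,\hat q),\qquad n^*(d,\eps)=\min\{n: R_{n,d}\le\eps\}.
\end{equation}
The class $\F_d$ contains the normal densities, products of Laplace or logistic densities, and the uniform densities on all convex bodies. Throughout, $G\sim N_d(0,I_d)$ has density $\gamma$, the density of $\sigma G$ is $\gamma_\sigma$, and $\Phi$ is the $N(0,1)$ c.d.f. The letters $c_0,C,C_1,C_2$ denote positive absolute constants, and $C$ may change between occurrences.

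\begin{remark}\label{rem:basic}
The $L_1$ distance is invariant under invertible affine maps, and convolution with a probability density does not increase it. Two further facts will be used.
\begin{enumerate}
\item[(i)] For densities $f,g$, we have $\|f-g\|_1=2-2\int\min(f,g)$. Hence $f\le Mg$ implies $\|f-g\|_1\le2(1-1/M)$.
\item[(ii)] For $v\in\R^d$, we have $\|\gamma_\sigma(\cdot-v)-\gamma_\sigma\|_1=4\Phi(\|v\|/2\sigma)-2\le\min(2,\|v\|/\sigma)$.
\end{enumerate}
\end{remark}

For fixed $d$, the problem is well understood. Cule et al. (2010) studied the multivariate maximum likelihood estimator (mle). Kim \& Samworth (2016) obtained minimax lower bounds under squared Hellinger loss, along with nearly matching rates for the mle when $d\le3$. Kur et al. (2019) showed that the mle is rate optimal up to a logarithmic factor for $d\ge4$; see also Han (2021). They also identified $n^{-2/(d+4)}$ as the minimax rate under $L_1$ loss, up to logarithmic factors and constants depending on $d$.

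These constants matter. The rate $n^{-2/(d+4)}$ is small only when $n$ is exponential in $d$, and a factor $d^{\,a}$ in the risk becomes a factor of about $d^{\,ad/2}$ in the sample size. The explicit upper bounds of Diakonikolas et al. (2017) and Carpenter et al. (2018) are of the form $n^*\le d^{O(d)}$ for fixed $\eps$. Even for the uniform density on a ball, the convex hull of the sample needs $d^{(1/2+o(1))d}$ points (Bonnet et al., 2019). In the other direction, Goyal \& Rademacher (2009) showed that learning a convex body requires $e^{\Omega(\sqrt d)}$ points, and Kur et al. (2019) raised this to $e^{\Omega(d)}$. To our knowledge, the following questions have remained open, for convex bodies as well as for $\F_d$: {\bf (i)} whether $d^{\Omega(d)}$ observations are necessary; {\bf (ii)} how $R_{n,d}$ depends on $n$ and $d$ jointly; and {\bf (iii)} whether the mle stays close to minimax as $d$ grows.

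We answer {\bf (i)} and {\bf (iii)} in the negative, and we answer {\bf (ii)} up to a logarithmic factor. For all $n,d\ge1$, we prove that
\begin{equation}\label{main}
c_0\,n^{-\frac{2}{d+4}}\;\le\;R_{n,d}\;\le\;C\,\ell\Big(1+\frac{\ell}{d}\Big)\,n^{-\frac{2}{d+4}},
\qquad \ell=\log(ed)+\frac{\log n}{d}.
\end{equation}
For fixed small $\eps$, this places $\log n^*$ between the orders $d$ and $d\log\log d$, where the previous upper bound was of order $d\log d$.

A related use of scale changes appears in Bhagwat \& Marchand (2022). For spherically symmetric unimodal models under $L_1$ loss, they showed that a plug-in density is improved by a slight scale expansion, which hedges against the error in the plugged-in location. Dilations have also been applied to convex hulls, by Ripley \& Rasson (1977) in set estimation and by Ludwig et al. (2006) in approximating a ball by polytopes. Gorodzha et al. (2026) recently showed that $\exp(O(\sqrt d/\eps))$ freely placed vertices suffice for the latter problem, where the body is known.

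We use a change of scale to absorb the error in an infinite-dimensional plug-in parameter, namely the map $T$ for which $T(G)\sim q$. Changing the scale by a factor $c$ costs $O(d(c-1))$ in $L_1$ loss. At the same cost, we can replace $T$ by a Gaussian average of itself, which is determined to high precision by few coefficients. A linear scale expansion then shows that the remaining error is harmless.

{\bf Section 2} develops the two scale modifications, linear and nonlinear. {\bf Section 3} contains the risk analysis: a covering bound for $\F_d$ in {\bf Section 3.1}, and the two halves of (\ref{main}) in {\bf Sections 3.2 and 3.3}. Examples, including convex bodies and the mle, appear in {\bf Section 4}. {\bf Section 5} describes what is left open.

\section{Scale modifications and $L_1$ loss}

\subsection{Linear scale expansions}

For $Y\sim q$, $z\in\R^d$ and $c\ge1$, the scale expansion of $q$ about $z$ is the density
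\[
q_{z,c}(y)=\frac1{c^d}\,q\Big(z+\frac{y-z}{c}\Big)
\]
of $cY-(c-1)z$.

\begin{lemma}\label{lem:expand}
Let $q\in\F_d$, and suppose that $q(z)\ge e^{-\kappa}\sup q$. Then $\|q_{z,c}-q\|_1\le2(d+\kappa)(c-1)$.
\end{lemma}
{\bf Proof.} Put $s=1-1/c$. By log-concavity,
\[
q_{z,c}(y)=(1-s)^d\,q\big((1-s)y+sz\big)\ge(1-s)^d\,q(y)^{1-s}q(z)^s\ge(1-s)^de^{-\kappa s}\,q(y).
\]
Since $1-(1-s)^de^{-\kappa s}\le(d+\kappa)s$ and $s\le c-1$, Remark \ref{rem:basic}(i) gives the bound. \qed

\medskip
Expansions about two different centres are translates of one another. This turns the cost of an expansion into a bound on the cost of a location error. We need two standard facts: a log-concave variable $W$ on $\R$ with standard deviation $\varsigma$ has $\PP(W\ge\E W)\ge1/e$, and its density is at most $1/\varsigma$ (Lov\'asz \& Vempala, 2007, Lemmas 5.4 and 5.5).

\begin{lemma}\label{lem:shift}
Let $q\in\F_d$ have covariance matrix at least $\frac12I_d$. Then, for $v\in\R^d$ and $\sigma>0$,
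\[
\|q(\cdot-v)-q\|_1\le90\,d\,\|v\|\qquad\text{and}\qquad\|q*\gamma_\sigma-q\|_1\le90\,d^{3/2}\sigma .
\]
\end{lemma}
{\bf Proof.} We may assume that $\E Y=0$. Let $z_0$ be a mode, $M=q(z_0)$, and $K=\{q\ge e^{-8d}M\}$, a closed convex set. Since $\sqrt{Mq(y)}\le q((y+z_0)/2)$, we have $\int\sqrt{Mq}\le2^d$. Therefore
\[
\PP(Y\notin K)\le e^{-4d}\int\sqrt{Mq}\le(2e^{-4})^d<0.04 .
\]
If $z\notin K$, there is a unit vector $u$ with $u^\top y<u^\top z\le\|z\|$ for all $y\in K$. As $u^\top Y$ is log-concave,
\[
0.04>\PP(u^\top Y\ge\|z\|)\ge e^{-1}-\sqrt2\,\|z\|,
\]
which forces $\|z\|>1/5$. Thus $K$ contains the ball of radius $1/5$ about the origin.

For $v\ne0$, take $z=v/(5\|v\|)$ and $c=1+\frac52\|v\|$. Then $q_{z,c}$ and $q_{-z,c}$ are the densities of $cY-v/2$ and $cY+v/2$, so that $q_{-z,c}=q_{z,c}(\cdot-v)$. Lemma \ref{lem:expand} with $\kappa=8d$ gives
\[
\|q(\cdot-v)-q\|_1\le\|q-q_{z,c}\|_1+\|q_{-z,c}-q\|_1\le36\,d\,(c-1)=90\,d\,\|v\|.
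\]
The second bound follows by averaging over $v=\sigma G$. \qed

\subsection{Scale modifications of a transport map}

We rely on the following results of Brenier (1991) and McCann (1997); see also Villani (2003, Theorems 2.12 and 4.8). For $q\in\F_d$, there is a convex function $\psi$ on $\R^d$ such that $T=\nabla\psi$ satisfies $T(G)\sim q$. This map is differentiable almost everywhere in the sense of Alexandrov. Its derivative $H$ is symmetric and nonnegative definite, and
\begin{equation}\label{MA}
q\big(T(x)\big)\det H(x)=\gamma(x)\quad\text{for almost all }x.
\end{equation}
For $c>1$, define the Mehler operator
\[
P_cf(x)=\E f\Big(\frac xc+\sqrt{1-c^{-2}}\;G\Big),
\]
acting coordinatewise on vector-valued functions. It is a self-adjoint contraction of $L_2(\gamma)$, and $P_cP_c=P_{c^2}$. When $T$ is linear, $P_cT=T/c$ is an ordinary change of scale. The next result shows that $P_c$ has a comparable effect for every log-concave $q$.

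\begin{theorem}\label{thm:smooth}
Let $q\in\F_d$ have transport map $T$, let $c>1$, and put $S=P_cT$. Then $S(G)$ has a density $\tilde q$ with $\tilde q\le c^{2d}q$. Consequently,
\[
\|\tilde q-q\|_1\le4d\log c .
\]
\end{theorem}
{\bf Proof.} Write $s^2=1-c^{-2}$. Fix $x$, and let $W=x/c+sG$. In part {\bf (A)} we bound the derivative of $S$ from below, and in part {\bf (B)} we average (\ref{MA}).

{\bf (A)} We have $T\in L_2(\gamma)$, because $q$ has finite second moments. The ratio of the density of $W$ to $\gamma$ is bounded, as are its derivatives in $x$, locally uniformly in $x$. Hence $S(x)=(T*\gamma_s)(x/c)$ is smooth. Its derivative $DS$ is symmetric, because $T$ is a gradient. For a unit vector $u$ and $h>0$,
\[
\frac{u^\top\{S(x+hu)-S(x)\}}{h}=\E\,\frac{u^\top\{T(W+hu/c)-T(W)\}}{h}.
\]
The integrand is nonnegative by convexity of $\psi$. Along a sequence $h\to0$, it converges almost surely to $u^\top H(W)u/c$. By Fatou's lemma, $H(W)$ is integrable and
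\begin{equation}\label{DS}
DS(x)\succeq c^{-1}\,\E H(W).
\end{equation}

{\bf (B)} The function $(y,A)\mapsto\log q(y)+\log\det A$ is concave and upper semicontinuous for $y\in\R^d$ and $A\succeq0$. Jensen's inequality and (\ref{MA}) yield
\[
\log q\big(S(x)\big)+\log\det\E H(W)\;\ge\;\E\log\gamma(W)\;=\;\log\gamma(x)+\frac{s^2}{2}\big(\|x\|^2-d\big).
\]
Using (\ref{DS}) and $s^2/2\le\log c$, we obtain
\[
q\big(S(x)\big)\det DS(x)\ge c^{-d}e^{-ds^2/2}\,\gamma(x)\ge c^{-2d}\,\gamma(x)\qquad\text{for all }x.
\]
In particular $DS$ is positive definite everywhere, so $S$ is one-to-one. For a Borel set $B$, a change of variables gives
\[
\PP\big(S(G)\in B\big)\le c^{2d}\int_{S^{-1}(B)}q(S(x))\det DS(x)\,dx\le c^{2d}\int_Bq .
\]
The $L_1$ bound follows from Remark \ref{rem:basic}(i), since $1-c^{-2d}\le2d\log c$. \qed

\begin{remark}
Averaging transport maps and using the concavity of $\log\det$ is the mechanism behind displacement convexity (McCann, 1997) and the transport proof of the reverse Brascamp--Lieb inequality (Barthe, 1998). Here the maps being averaged are translates of a single map, and the purpose is to gain smoothness.
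\end{remark}

\section{Risk analysis and minimax findings}

For $0<\eps\le1$, we write
\begin{equation}
\lambda=\log(ed/\eps),\qquad\Lambda=\lambda(1+\lambda/d),
\end{equation}
so that $1\le\lambda\le\Lambda$. Let $\F_d^0$ consist of those $q\in\F_d$ whose mean has norm at most $1$ and whose covariance matrix lies between $\frac12I_d$ and $2I_d$. The norm of $L_2(\gamma)$, for scalar or vector-valued functions, is denoted by $\|\cdot\|_\gamma$.

\subsection{Covering the log-concave class}

Truncated Hermite expansions were used by Klivans et al. (2008) to learn convex sets under a normal distribution. We apply a weighted version to the map $S$. The following lemma is a form of the classical diagonalization of Gaussian kernels (e.g., Zhu et al., 1998), and it is proved in the Appendix.

\begin{lemma}\label{lem:hermite}
Let $c>1$ and $\beta>0$, and put
\[
b=1-c^{-4},\qquad a=\frac{\beta b(1+\beta)}{2(1+\beta b)},\qquad w(x)=e^{-a\|x\|^2/2}.
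\]
For each integer $m\ge0$, there is an orthogonal projection $\Pi$ of $L_2(\gamma)$, of rank $\binom{m+d}{d}$, such that
\[
\|(I-\Pi)(w\,P_cf)\|_\gamma\le(1+\beta b)^{-(m+1)/2}\,\|f\|_\gamma\qquad\text{for all }f\in L_2(\gamma).
\]
\end{lemma}

\begin{theorem}\label{thm:entropy}
There is an absolute constant $C_1\ge1$ such that, for all $d\ge1$ and $0<\eps\le1$, the class $\F_d^0$ can be partitioned into $M$ subsets of $L_1$ diameter at most $7\eps$, where
\[
\log M\le\lambda\,\Big(\frac{C_1\Lambda}{\eps}\Big)^{d/2}.
\]
\end{theorem}
{\bf Proof.} Set
\[
c=e^{\eps/(4d)},\qquad\beta^2=\frac{\lambda d}{\eps(\lambda+d)},\qquad\sigma=\frac{\eps}{90\,d^{3/2}},\qquad\delta=\eps\,\sigma\,e^{-3\lambda},
\]
and take $b,a,w$ from Lemma \ref{lem:hermite}. Note that $\eps/(2d)\le b\le\eps/d$. To each $q\in\F_d^0$ we attach the map $S=P_cT$ and the density $\tilde q$ of Theorem \ref{thm:smooth}. Part {\bf (A)} shows that
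\begin{equation}\label{implic}
\|w(S-S')\|_\gamma\le\delta\quad\Longrightarrow\quad\|q-q'\|_1\le7\eps
\end{equation}
for $q,q'\in\F_d^0$. Part {\bf (B)} partitions the set of functions $wS$ accordingly.

{\bf (A)} Lemma \ref{lem:shift} gives $\|q-q*\gamma_\sigma\|_1\le\eps$, and Theorem \ref{thm:smooth} gives $\|q*\gamma_\sigma-\tilde q*\gamma_\sigma\|_1\le\eps$. The same bounds hold for $q'$. Since $(\tilde q*\gamma_\sigma)(y)=\E\gamma_\sigma(y-S(G))$, Remark \ref{rem:basic}(ii) leads to
\begin{equation}\label{four}
\|q-q'\|_1\le4\eps+\E\min\Big(2,\frac{\|S(G)-S'(G)\|}{\sigma}\Big).
\end{equation}
Let $\Omega=\{x:\|x\|^2\le4(\lambda+d)\}$. Then
\[
\PP(G\notin\Omega)\le e^{-\lambda-d}\,\E e^{\|G\|^2/4}=e^{-\lambda-d}\,2^{d/2}\le\eps .
\]
Since $\beta^2\ge1/2$, we have $1+\beta\le3\beta$, and so $2a\le3\beta^2b\le3\lambda/(\lambda+d)$. Thus $w\ge e^{-3\lambda}$ on $\Omega$. The expectation in (\ref{four}) is therefore at most
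\[
2\eps+\sigma^{-1}e^{3\lambda}\,\|w(S-S')\|_\gamma,
\]
and (\ref{implic}) follows.

{\bf (B)} For $Y\sim q\in\F_d^0$, we have $\|T\|_\gamma^2=\E\|Y\|^2\le3d$. From the definitions,
\[
\frac{\sqrt{3d}}{\delta}=90\sqrt3\,\frac{d^2}{\eps^2}\,e^{3\lambda}\le22\,e^{5\lambda},
\qquad(\beta b)^2\le\frac{\lambda\eps}{d(\lambda+d)}\le1 .
\]
The second inequality gives $\log(1+\beta b)\ge\beta b/2\ge\beta\eps/(4d)$. Choose
\[
m=\Big\lfloor\frac{80\,\lambda d}{\beta\eps}\Big\rfloor=\big\lfloor80\,d\,\sqrt{\Lambda/\eps}\,\big\rfloor .
\]
Applied to each coordinate of $T$, Lemma \ref{lem:hermite} gives
\begin{equation}\label{tail}
\|(I-\Pi)(wS)\|_\gamma\le\sqrt{3d}\;e^{-10\lambda}\le\delta/4 .
\end{equation}
The functions $\Pi(wS)$ lie in a ball of radius $\sqrt{3d}$ in a Euclidean space of dimension
\[
D=d\binom{m+d}{d}\le d\,\{e(1+m/d)\}^d\le d\,(81e)^d\,(\Lambda/\eps)^{d/2}.
\]
This ball can be covered by at most $(1+8\sqrt{3d}/\delta)^D\le e^{11\lambda D}$ balls of radius $\delta/4$. Assign each $q$ to the first of these balls that contains $\Pi(wS)$. If $q$ and $q'$ are assigned to the same ball, then (\ref{tail}) gives $\|w(S-S')\|_\gamma\le\delta$, and (\ref{implic}) applies. Finally, $\log M\le11\lambda D$ and $11d\le11^d$, so we may take $C_1=(891e)^2$. \qed

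\begin{remark}
The gain in the dimension arises as follows. The $L_1$ budget allows $c-1$ of order $\eps/d$. The operator $P_c$ multiplies Hermite coefficients of degree $k$ by $c^{-k}$, so only degrees up to about $(d/\eps)\log(d/\eps)$ matter. In $d$ variables, the number of monomials of degree at most $td$ is at most $\{e(1+t)\}^d$, with no factor $d^{\,d}$. The weight $w$ serves to reduce the exponent from $d$ to $d/2$.
\end{remark}

\subsection{An upper bound for the minimax risk}

We use the minimum distance method of Yatracos (1985), in the following form (Devroye \& Lugosi, 2001, Theorem 6.3 and Chapter 2). Given densities $q_1,\ldots,q_M$ and $k$ independent observations from any density $q$, one can select $\hat q\in\{q_1,\ldots,q_M\}$ so that
\begin{equation}\label{yat}
\E\|\hat q-q\|_1\le3\min_j\|q_j-q\|_1+4\sqrt{\frac{\log(2M^2)}{2k}} .
\end{equation}

\begin{theorem}\label{thm:upper}
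There is an absolute constant $C_2\ge1$ with the following property. If $0<\eps\le1$ and
\begin{equation}\label{nbig}
n\ge(C_2\Lambda/\eps)^{(d+4)/2},
\end{equation}
then there is an estimator $\hat q$, with values in $\F_d$, such that $R(q,\hat q)\le30\eps$ for all $q\in\F_d$.
\end{theorem}
{\bf Proof.} {\bf (A)} We first standardize the data. Let $\bar X$ and $\hat\Sigma$ be the mean and covariance matrix of the first $n_1=\lfloor n/2\rfloor$ observations, with divisor $n_1$. Write $q^*$ for the conditional density of $\hat\Sigma^{-1/2}(Y-\bar X)$ given these observations, where $Y\sim q$ is independent of them.

Let $\mu$ and $\Sigma$ be the mean and covariance matrix of $q$. Put $Z_i=\Sigma^{-1/2}(X_i-\mu)$, and define $\bar Z$ and $\hat\Sigma_Z$ from $Z_1,\ldots,Z_{n_1}$ in the same way. With $\|\cdot\|_F$ the Frobenius norm, consider the event
\[
\mathcal E=\Big\{\|\bar Z\|\le\tfrac12,\quad\Big\|\frac1{n_1}\sum_{i\le n_1}Z_iZ_i^\top-I_d\Big\|_F\le\tfrac14\Big\}.
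\]
On $\mathcal E$, the eigenvalues of $\hat\Sigma_Z$ lie in $[1/2,5/4]$. Their reciprocals are the eigenvalues of the covariance matrix of $q^*$. The mean of $q^*$ has squared norm $\bar Z^\top\hat\Sigma_Z^{-1}\bar Z\le1/2$. Hence $q^*\in\F_d^0$ on $\mathcal E$.

Log-concavity gives $\E\|Z_1\|^4\le Cd^2$ (Lov\'asz \& Vempala, 2007, Theorem 5.22). By Chebyshev's inequality, $\PP(\mathcal E^c)\le Cd^2/n$. Since (\ref{nbig}) implies $n\ge C_2^{(d+4)/2}/\eps$, this probability is at most $\eps$ when $C_2$ is large enough.

{\bf (B)} Choose one density from each subset in Theorem \ref{thm:entropy}. Apply (\ref{yat}) to the remaining $k\ge n/2$ observations, after standardizing them, and transform the selected density back to the original coordinates. If $\hat\Sigma$ is singular, use any fixed member of $\F_d$.

For $C_2\ge C_1$, condition (\ref{nbig}) gives $n\eps^2\ge\max(1,\log M)$. On $\mathcal E$, the conditional expected loss is thus at most $21\eps+4\sqrt3\,\eps\le28\eps$. The loss never exceeds $2$, so the risk is at most $30\eps$. \qed

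\subsection{A lower bound for the minimax risk}

We now show that the rate in Theorem \ref{thm:upper} cannot be improved by a factor tending to zero with $d$. The construction uses randomly placed, overlapping perturbations. It is in the spirit of Nazarov (2003) and of the lower bound of Kur et al. (2019) for convex bodies.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c_0>0$ such that $R_{n,d}\ge c_0\,n^{-2/(d+4)}$ for all $n,d\ge1$.
\end{theorem}
{\bf Proof.} Put $t=10^{-9}n^{-2/(d+4)}$ and $r^2=(d+2)t$. Let $v$ be the volume of a ball of radius $r$, and let $\eta=(2\pi)^{-d/2}v$. The unit ball has volume at most $(2\pi e/d)^{d/2}$, so $\eta\le(9t)^{d/2}$. It follows that
\begin{equation}\label{eta}
\eta\le10^{-4}\qquad\text{and}\qquad n\eta t^2\le1/4 .
\end{equation}

{\bf (A)} We construct a family of densities. For $z\in\R^d$, let
\[
b_z(y)=\tfrac12\big(r^2-\|y-z\|^2\big)_+,\qquad h_z=1-e^{-b_z}.
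\]
Integration in polar coordinates gives $\int b_z=vt$ and $\int b_z^2\le2vt^2$. Hence $vt(1-t)\le\int h_z\le vt$.

Let $\{z_j\}$ be a Poisson process on $\R^d$ with intensity $1/v$. Let $A_j$ be the set of points within distance $r$ of $z_j$ and of no other $z_i$. Define
\[
u_j=\int h_{z_j}\gamma,\qquad p_j=\int_{A_j}h_{z_j}\gamma,
\]
so that $p_j\le u_j\le\eta t$. A fixed point is within distance $r$ of no point of the process with probability $e^{-1}$. By Mecke's formula,
\[
\E\sum_ju_j\le t,\qquad\E\sum_jp_j\ge t(1-t)/e .
\]
Therefore some realization has $\sum_j(p_j-u_j/6)\ge t/6$. In this realization, the indices with $p_j>u_j/6$ have total $p_j$ at least $t/6$. Selecting such indices one at a time, we obtain a finite set $J$ with
\[
t/7\le\sum_{j\in J}p_j\le t,\qquad\sum_{j\in J}u_j\le6t .
\]
For $\omega\in\{0,1\}^J$, define
\[
g_\omega=\gamma\,\exp\big(-\max_{j\in J}\omega_jb_{z_j}\big),\qquad N_\omega=\int g_\omega,\qquad q_\omega=g_\omega/N_\omega .
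\]
Each function $\|y\|^2/2+b_z(y)$ is the maximum of $\|y\|^2/2$ and an affine function. Hence $q_\omega\in\F_d$. Moreover, $1/2\le1-6t\le N_\omega\le1$.

{\bf (B)} We apply Assouad's argument. Suppose that $\omega$ and $\omega'$ differ only in coordinate $j$. Then
\[
\int_{A_j}|g_\omega-g_{\omega'}|=p_j,\qquad|N_\omega-N_{\omega'}|\le u_j,\qquad
\int(\sqrt{g_\omega}-\sqrt{g_{\omega'}})^2\le\frac14\int b_{z_j}^2\gamma\le\frac{\eta t^2}2 .
\]
In a Hilbert space, $\big\|f/\|f\|-f'/\|f'\|\big\|^2\le\|f-f'\|^2/(\|f\|\|f'\|)$. Consequently $\int(\sqrt{q_\omega}-\sqrt{q_{\omega'}})^2\le\eta t^2$. By (\ref{eta}), the total variation distance between the two laws of $X$ is at most $\sqrt{n\eta t^2}\le1/2$. For any estimator $\hat g$, it follows that
\[
\E_\omega\int_{A_j}|\hat g-g_\omega|+\E_{\omega'}\int_{A_j}|\hat g-g_{\omega'}|\ge p_j/2 .
\]
Now let $\omega$ be uniformly distributed. Since the $A_j$ are disjoint,
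\[
\E\|\hat g-g_\omega\|_1\ge\frac14\sum_{j\in J}p_j\ge\frac t{28}.
\]
Given $\hat q$, take $\hat g=\bar N\hat q$, where $\bar N=\E N_\omega\le1$. Then
\[
\|\hat g-g_\omega\|_1\le\|\hat q-q_\omega\|_1+|N_\omega-\bar N| .
\]
The Efron--Stein inequality gives $\operatorname{Var}N_\omega\le\frac14\sum_{j\in J}u_j^2\le\frac32\eta t^2$. By (\ref{eta}), $\E|N_\omega-\bar N|\le t/56$. Thus $\E\|\hat q-q_\omega\|_1\ge t/56$, as required. \qed

\begin{corollary}\label{cor:main}
The bounds (\ref{main}) hold for all $n,d\ge1$. Moreover, for $0<\eps\le1$,
\[
(c_0/\eps)^{(d+4)/2}\le n^*(d,\eps)\le(C\Lambda/\eps)^{(d+4)/2}.
\]
In particular, for fixed $\eps$ and $d\ge2$, we have $n^*(d,\eps)\le(C_\eps\log d)^{d/2}$, with $C_\eps$ depending only on $\eps$.
\end{corollary}
{\bf Proof.} The lower bounds follow from Theorem \ref{thm:lower}. For the upper bound in (\ref{main}), put
\[
\eps=4C_2\,\ell(1+\ell/d)\,n^{-2/(d+4)}.
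\]
If $\eps>1$, use $R_{n,d}\le2$. Otherwise, $\eps\ge n^{-2/(d+4)}$ gives $\lambda\le2\ell$ and $\Lambda\le4\ell(1+\ell/d)$. Thus (\ref{nbig}) holds, and $R_{n,d}\le30\eps$.

The upper bound on $n^*$ is Theorem \ref{thm:upper} applied with $\eps/30$, which changes $\Lambda$ by at most an absolute factor. For fixed $\eps$, we have $\Lambda=O(\log d)$, and the extra factor $(C\Lambda/\eps)^2$ is absorbed into $C_\eps^{d/2}$. \qed

\section{Examples}

We first compute the nonlinear scale modification in two cases. We then turn to convex bodies and to the mle.

\begin{example}
If $q$ is the $N_d(\mu,\Sigma)$ density, then $T(x)=\mu+\Sigma^{1/2}x$ and $S(x)=\mu+\Sigma^{1/2}x/c$. Here $q$ is exactly the scale expansion of $\tilde q$ about $\mu$ by the factor $c$. When $\Sigma$ is a multiple of $I_d$, this is the modification studied by Bhagwat \& Marchand (2022).

If $q$ is uniform on $[0,1]^d$, then $T_i(x)=\Phi(x_i)$ and $S_i(x)=\Phi(x_i/\sqrt{2c^2-1})$. The support is unchanged, but mass moves away from the faces, and $\sup\tilde q=(2c^2-1)^{d/2}$. This agrees with $c^{2d}$ to first order at $c=1$. The exponent $2d$ in Theorem \ref{thm:smooth} therefore cannot be lowered.
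\end{example}

\begin{example}
Let $q_K$ be the uniform density on an unknown convex body $K$, and let $|\cdot|$ denote volume. In the proof of Theorem \ref{thm:upper}, we may keep only those subsets of the partition that contain a uniform density, and choose such a density from each. The estimator is then $q_{\hat K}$ for a convex body $\hat K$. By Remark \ref{rem:basic}(i),
\[
\frac{|K\triangle\hat K|}{\max(|K|,|\hat K|)}\le2-\frac{2\,|K\cap\hat K|}{\max(|K|,|\hat K|)}=\|q_K-q_{\hat K}\|_1 .
\]
Hence every convex body in $\R^d$ can be learned from $(C_\eps\log d)^{d/2}$ uniform points, with expected relative error $\eps$ in symmetric difference. No smoothness, symmetry or prior knowledge of its position is needed.
\end{example}

\begin{example}
The log-concave mle is supported on the convex hull of the sample (Cule et al., 2010). Consider any density estimator with this property, and let $q$ be uniform on the unit ball, with $d\ge2$. A standard cap argument bounds the mass of the hull.

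Let $r=4^{-1/d}$, so that $\PP(\|Y\|\le r)=1/4$ and $1-r^2\le3/d$. If $Y$ lies in the hull and $\|Y\|>r$, then for some $i$ the cosine $V_i$ of the angle between $Y$ and $X_i$ exceeds $r$. Given $X$, each $V_i$ has density proportional to $(1-v^2)^{(d-3)/2}$ on $(-1,1)$. The substitution $1-v^2=(1-r^2)(1-u^2)$ yields
\[
\PP(V_i>r\mid X)\le\tfrac12(1-r^2)^{(d-1)/2}.
\]
So, whenever $n\le\frac12(d/3)^{(d-1)/2}$, the hull has $q$-probability at most $1/2$. The $L_1$ loss is then at least $1$, whatever the sample.

For large $d$ and the largest such $n$, Corollary \ref{cor:main} gives $R_{n,d}\le C(\log d)/d$. The worst-case risk of the mle thus exceeds the minimax risk by a factor of at least $d/(C\log d)$. This answers question {\bf (iii)}.
\end{example}

\section{Concluding remarks}

We have shown that log-concave densities, and convex bodies in particular, can be estimated under $L_1$ loss from $\exp\{O(d\log\log d)\}$ observations. The sample size $d^{\Omega(d)}$ is thus needed by estimators supported on the convex hull, but not by the problem itself. The main step was to trade a change of scale of order $1/d$ for smoothness of a transport map.

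Two matters are not settled here. First, the bounds in (\ref{main}) differ by the factor $\ell(1+\ell/d)$. The factor $\log d$ enters because Lemma \ref{lem:shift} is applied to location errors that are polynomially small in $d$. We do not know whether it can be removed, that is, whether $n^*(d,\eps)=e^{O(d)}$ for fixed $\eps$. Second, our estimator searches a very large finite set. It would be useful to attain the same sample size with a running time polynomial in $n$.

\section*{Appendix}

{\bf Proof of Lemma \ref{lem:hermite}.} Let $Af=w\,P_cf$, so that $AA^*f=w\,P_{c^2}(wf)$. Put $\theta=1+\beta b$. The definition of $a$ is equivalent to
\[
\frac{\beta(1-b)}{\theta}=\beta-2a,
\]
and in particular $\beta>a$. Let $E_j$ be the space of functions $e^{-(\beta-a)\|x\|^2/2}\,\pi(x)$, where $\pi$ is a polynomial of degree at most $j$. Set $E_{-1}=\{0\}$. The dimension of $E_j$ is $\binom{j+d}{d}$. The union of these spaces is dense in $L_2(\gamma)$, because polynomials are dense in $L_2$ of any Gaussian weight.

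Completing the square gives
\[
P_{c^2}\big(e^{-\beta\|\cdot\|^2/2}\,\pi\big)(x)
=\theta^{-d/2}\,\exp\Big(-\frac{\beta(1-b)\|x\|^2}{2\theta}\Big)\;\E\,\pi\Big(\frac{x}{c^2\theta}+\sqrt{\frac b\theta}\;G\Big).
\]
After multiplication by $w$, the Gaussian factor is again $e^{-(\beta-a)\|x\|^2/2}$. Hence $AA^*$ maps $E_j$ into itself. Modulo $E_{j-1}$, it acts on $E_j$ as multiplication by
\[
\mu_j=\theta^{-d/2}(c^2\theta)^{-j}\le\theta^{-j}.
\]
Since $AA^*$ is self-adjoint, it equals $\mu_jI$ on the orthogonal complement of $E_{j-1}$ in $E_j$. Let $\Pi$ be the orthogonal projection onto $E_m$. Then
\[
\|(I-\Pi)A\|^2=\|(I-\Pi)AA^*(I-\Pi)\|=\mu_{m+1}\le\theta^{-(m+1)}. \qquad\qed
\]

\small
\section*{References}
\setlength{\parindent}{0pt}\setlength{\parskip}{5pt}

Barthe, F. (1998). On a reverse form of the Brascamp--Lieb inequality. {\it Inventiones Mathematicae}, {\bf 134}, 335--361.

Bhagwat, P. \& Marchand, \'E. (2022). Predictive density estimators with integrated $L_1$ loss. arXiv:2210.00972.

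Bonnet, G., Chasapis, G., Grote, J., Temesvari, D. \& Turchi, N. (2019). Threshold phenomena for high-dimensional random polytopes. {\it Communications in Contemporary Mathematics}, {\bf 21}, 1850038.

Brenier, Y. (1991). Polar factorization and monotone rearrangement of vector-valued functions. {\it Communications on Pure and Applied Mathematics}, {\bf 44}, 375--417.

Carpenter, T., Diakonikolas, I., Sidiropoulos, A. \& Stewart, A. (2018). Near-optimal sample complexity bounds for maximum likelihood estimation of multivariate log-concave densities. {\it Proceedings of the 31st Conference on Learning Theory}.

Cule, M., Samworth, R. \& Stewart, M. (2010). Maximum likelihood estimation of a multi-dimensional log-concave density. {\it Journal of the Royal Statistical Society, Series B}, {\bf 72}, 545--607.

Devroye, L. \& Lugosi, G. (2001). {\it Combinatorial methods in density estimation}. Springer, New York.

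Diakonikolas, I., Kane, D.M. \& Stewart, A. (2017). Learning multivariate log-concave distributions. {\it Proceedings of the 30th Conference on Learning Theory}.

Gorodzha, Y., Hoehner, S. \& Kur, G. (2026). Approximating the Euclidean ball by polytopes: Surprising rates in high dimensions. arXiv:2610.34651.

Goyal, N. \& Rademacher, L. (2009). Learning convex bodies is hard. {\it Proceedings of the 22nd Conference on Learning Theory}.

Han, Q. (2021). Set structured global empirical risk minimizers are rate optimal in general dimensions. {\it Annals of Statistics}, {\bf 49}, 2642--2671.

Kim, A.K.H. \& Samworth, R.J. (2016). Global rates of convergence in log-concave density estimation. {\it Annals of Statistics}, {\bf 44}, 2756--2779.

Klivans, A.R., O'Donnell, R. \& Servedio, R.A. (2008). Learning geometric concepts via Gaussian surface area. {\it Proceedings of the 49th IEEE Symposium on Foundations of Computer Science}, 541--550.

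Kur, G., Dagan, Y. \& Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.

Lov\'asz, L. \& Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. {\it Random Structures and Algorithms}, {\bf 30}, 307--358.

Ludwig, M., Sch\"utt, C. \& Werner, E. (2006). Approximation of the Euclidean ball by polytopes. {\it Studia Mathematica}, {\bf 173}, 1--18.

McCann, R.J. (1997). A convexity principle for interacting gases. {\it Advances in Mathematics}, {\bf 128}, 153--179.

Nazarov, F. (2003). On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. {\it Geometric Aspects of Functional Analysis}, Lecture Notes in Mathematics, {\bf 1807}, 169--187.

Ripley, B.D. \& Rasson, J.-P. (1977). Finding the edge of a Poisson forest. {\it Journal of Applied Probability}, {\bf 14}, 483--491.

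Villani, C. (2003). {\it Topics in optimal transportation}. American Mathematical Society, Providence.

Yatracos, Y.G. (1985). Rates of convergence of minimum distance estimators and Kolmogorov's entropy. {\it Annals of Statistics}, {\bf 13}, 768--774.

Zhu, H., Williams, C.K.I., Rohwer, R. \& Morciniec, M. (1998). Gaussian regression and optimal finite dimensional linear models. {\it Neural Networks and Machine Learning}, Springer, Berlin.

\end{document}
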